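\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf{E}\,}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\M}{\mathbb M}
\newcommand{\N}{\mathcal N}
\newcommand{\PP}{\mathcal P}

\begin{document}
\title{\bf On the Local Spectrum of Arbitrary Polynomials in Independent Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an invariance principle for the individual eigenvalues of an arbitrary
noncommutative polynomial, self-adjoint or not, in independent i.i.d.\ and Wigner
matrices of order $n$ and their adjoints. The entries have eight moments and may be
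discrete. Take any disc in which the Gaussian model has at most $n^c$ eigenvalues.
It may lie in the bulk, at an edge, on the real axis or at a singular point of the
spectrum. Up to an error $n^{-c}$, the local statistics in this disc are those of the
Gaussian model, reweighted by an explicit function of two traces of each matrix.
The weight does not depend on the polynomial, and it involves the entry laws only through
their fourth cumulants. If these vanish, every local limit theorem for a polynomial in
Gaussian matrices is universal. The proof uses no local law and no bound for the least
singular value.
\end{abstract}

\section{Introduction}
Fix $m\ge1$ and real random variables $\xi_1,\dots,\xi_m$ with
$$
\E\xi_\nu=0,\qquad \E\xi_\nu^2=1,\qquad \E\xi_\nu^8<\infty,
$$
and put $\kappa_\nu=\E\xi_\nu^4-3$. Let $X=(X^{(1)},\dots,X^{(m)})$ be a tuple of independent real
$n\times n$ matrices, where $X^{(\nu)}$ has one of three types $\epsilon_\nu\in\{0,1,-1\}$.
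For type $0$ all entries are independent copies of $\xi_\nu$. For type $1$ the matrix is
symmetric and for type $-1$ it is skew-symmetric. In these two cases the entries on and above the
diagonal are independent, those above the diagonal are copies of $\xi_\nu$, and for type $1$
the diagonal entries are copies of $\sqrt2\,\xi_\nu$. We write $G$ for the tuple of the same types
built from standard normal variables. The space of all $m$-tuples of real $n\times n$ matrices is $\M$,
and $\M_0$ is the subspace of tuples with the prescribed symmetries.

A \emph{polynomial of length $\ell$} is a square matrix $W(X)$, of any order, which is a sum
of at most $\ell$ terms
$$
B_0Y_1B_1Y_2\cdots Y_jB_j,\qquad 0\le j\le \ell .
$$
Here each $Y_i$ is one of the $X^{(\nu)}$ or its transpose, and the $B_i$ are arbitrary
deterministic complex matrices of compatible sizes. They may depend on $n$, and they absorb the
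normalization $n^{-1/2}$. Complex i.i.d.\ matrices and Hermitian Wigner matrices with independent real
and imaginary parts enter as $X^{(1)}+\sqrt{-1}\,X^{(2)}$.

Let $O$ be a Haar distributed element of the orthogonal group $\mathrm O(n)$, and let $\zeta_1,\dots,\zeta_m$ be centered normal
variables with a fixed variance $s^2\ge0$, all independent of each other and of $X$ and $G$. We evaluate $W$ at
$$
\widehat X^{(\nu)}=e^{\zeta_\nu/n}\,OX^{(\nu)}O^T .
$$
With $w_\nu=1+|\epsilon_\nu|$, we assume that
$$
\sigma_\nu^2:=w_\nu(2+\kappa_\nu)+4s^2>0,\qquad \nu=1,\dots,m.
$$
Thus one may take $s=0$ unless some $\xi_\nu$ is a random sign, and in that case any $s>0$ will do.
The rotation $O$ only puts the $B_i$ in generic position. For a noncommutative polynomial in
the usual sense, with scalar or matrix coefficients, it does not change the spectrum. So for such
polynomials and $s=0$ the results below are statements about $W(X)$ itself.

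Define
\begin{align*}
R_\nu&=\frac1n\Tr X^{(\nu)}X^{(\nu)T}-n-\epsilon_\nu,\\
T_\nu&=\frac1{n^2}\Tr\big(X^{(\nu)}X^{(\nu)T}\big)^2-2n-4\epsilon_\nu-1-4R_\nu,
\end{align*}
and $y(X)=(R_\nu,T_\nu)_{\nu\le m}\in\mathbb R^{2m}$. Let $g$ and $g_0$ be the densities of the normal laws
$$
\bigotimes_{\nu}N(0,\sigma_\nu^2)\otimes N(\kappa_\nu,4w_\nu)\qquad\text{and}\qquad
\bigotimes_{\nu}N(0,2w_\nu)\otimes N(0,4w_\nu).
$$
Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$\chi_n(y)=\chi(|y|^2/(\delta\log n))$, where $\delta>0$ is a small constant depending only on $m$.
The weight is
$$
L_n=\chi_n(y(G))\,\frac{g(y(G))}{g_0(y(G))}.
$$
The cutoff merely discards large deviations. We have $\E L_n=1+O(n^{-c})$, and if $s=0$ and
all $\kappa_\nu=0$, then $\E|L_n-1|=O(n^{-c})$.

Our main theorem reads as follows.

\begin{thm}\label{main}
There is $c>0$, depending only on $m$, $s$ and the laws of the $\xi_\nu$, with the following property.
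For $i=1,\dots,k$ let $W_i$ be a polynomial of length at most $n^c$, let $z_i\in\mathbb C$ and $\rho_i>0$, and let
$f_i$ be a real $C^2$ function supported in the unit disc with $|\Delta f_i|\le1$. Put
$$
S_i(X)=\sum_{\lambda}f_i\Big(\frac{\lambda-z_i}{\rho_i}\Big),
$$
where $\lambda$ runs over the eigenvalues of $W_i(X)$, with multiplicity. Let $\pi_n$ be the probability that for
some $i$ the matrix $W_i(G)$ has more than $n^c$ eigenvalues in the disc $|z-z_i|<2\rho_i$.
Then for every $1$-Lipschitz function $F:\mathbb R^k\to[-1,1]$,
$$
\Big|\E F\big(S_1(\widehat X),\dots,S_k(\widehat X)\big)-\E L_nF\big(S_1(G),\dots,S_k(G)\big)\Big|
\le C\,(n^{-c}+\pi_n^{c}).
$$
The constant $C$ depends only on $k$, $m$, $s$ and the laws of the $\xi_\nu$.
\end{thm}

\begin{cor}\label{limit}
Let $W_n$ be polynomials of bounded length, $z_n\in\mathbb C$ and $\rho_n>0$. Let $\Xi_n(X)$ be the point process
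of the eigenvalues of $(W_n(X)-z_n)/\rho_n$. Suppose that $\Xi_n(G)$ converges in distribution, for the vague topology, to a
locally finite point process $\Xi$.

{\rm(a)} If $s=0$ and all $\kappa_\nu=0$, then $\Xi_n(\widehat X)$ converges in distribution to $\Xi$.

{\rm(b)} In general the sequence $\Xi_n(\widehat X)$ is tight. The law of each limit point and the law of $\Xi$ are mutually
absolutely continuous.
\end{cor}

Behind Theorem \ref{main} there is an invariance principle for determinants, which needs no assumption on the spectrum at all.

\begin{defn}
A tuple $A\in\M$ is \emph{simple} if one of its components has rank at most one and the others vanish.
The class $\PP_r$ consists of the complex polynomials $p$ on $\M$ such that $t\mapsto p(X+tA)$ has degree at most
$r$ for every $X\in\M$ and every simple $A$.
\end{defn}

If $W$ has length $\ell$ and $A$ is simple, then $W(X+tA)-W(X)$ has rank at most $\ell^2$, and its entries have degree
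at most $\ell$ in $t$. Hence
\begin{equation}\label{detclass}
\det(W-z)\in\PP_{\ell^3}\qquad\text{for every }z\in\mathbb C.
\end{equation}
We regard $\log p$ as a point of the cylinder $\mathbb C/2\pi\sqrt{-1}\,\mathbb Z$.

\begin{thm}\label{det}
With constants $c$ and $C$ as in Theorem \ref{main}, let $r\le n^c$ and let $p_1,\dots,p_k\in\PP_r$, none of them
identically zero on $\M_0$. Then $\Pr\{p_i(\widehat X)=0\}\le Cn^{-c}$, and for every $1$-Lipschitz $F$ with $|F|\le1$,
$$
\Big|\E F\big(\log p_1(\widehat X),\dots,\log p_k(\widehat X)\big)-\E L_nF\big(\log p_1(G),\dots,\log p_k(G)\big)\Big|\le Cn^{-c}.
$$
Here $F$ is given the value $0$ if some $p_i$ vanishes.
\end{thm}

\begin{rem}
The polynomials $R_\nu$ and $T_\nu$ belong to $\PP_4$, so the weight cannot be omitted from Theorem \ref{det}.
Nor can the condition $\sigma_\nu>0$, since $R_\nu(X)=0$ for a sign matrix. For a product of the matrices $X^{(\nu)}$
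the factors $e^{\zeta_\nu/n}$ multiply all eigenvalues by one number $1+O(1/n)$. In that case they can be removed from
Corollary \ref{limit} whenever $|z_n|=o(n\rho_n)$.
\end{rem}

\subsection{Discussion of results}
G\"otze and Tikhomirov \cite{GT} and O'Rourke and Soshnikov \cite{OS} showed that the limiting eigenvalue distribution of a
product of independent i.i.d.\ matrices does not depend on the law of the entries. This raises two questions. Does the same hold for every
polynomial? And does it hold for individual eigenvalues?

On the global scale, Gaussian polynomials were treated by Cook, Guionnet and Husson \cite{CGH}, by Han \cite{H1}, and in full
generality by Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ}. Han \cite{H2} extended the global law to
entries with a bounded density.

On the local scale, the four moment theorems of Tao and Vu \cite{TV1,TV2} concern a single Wigner or i.i.d.\ matrix. For a
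single i.i.d.\ matrix the moment matching was later removed, see \cite{CES,MO,DY}. Kopel, O'Rourke and Vu \cite{KOV} proved a four
moment theorem for products in the bulk. For self-adjoint polynomials, Figalli and Guionnet \cite{FG} treated small
perturbations of a Gaussian matrix. Recently Guionnet, Huang and Wang \cite{GHW} proved bulk universality for noncomposite self-adjoint
polynomials in Wigner matrices, outside a finite set of energies. These works rest on local laws or rigidity estimates, and so on
an analysis of the particular model near the particular point.

Theorem \ref{main} holds uniformly over all polynomials and all points. It covers non-Hermitian polynomials with adjoints,
the boundary of the spectrum, real eigenvalues, and the edges, exceptional energies and composite polynomials left aside in
\cite{GHW}. It also covers the smallest singular values of $W-z$ and joint statistics of several polynomials. The third moments are free,
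and the effect of the fourth moments is given exactly. Theorem \ref{det} determines the law of $\log\det(W-z)$ to precision
$n^{-c}$, whereas the logarithmic potential method of \cite{GT} requires precision $o(n)$.

These are comparison theorems, and they do not identify the Gaussian limits. For $\kappa_\nu\ne0$ the weight disappears from
Corollary \ref{limit} whenever $\Xi_n(G)$ is asymptotically independent of $y(G)$. That is a question about Gaussian matrices alone, and
we do not settle it. In particular we do not reprove the two moment results of \cite{CES,MO,DY,GHW}.

The proof has three parts. In Sections \ref{aux} and \ref{gauss} we show that at a Gaussian point each differentiation of
$p\in\PP_r$ in an entry gains a factor close to $n^{-1/2}$, simultaneously for derivatives of all orders. In Section \ref{comp}
we replace $|p|$ by a weighted norm of all its derivatives. The logarithm of this norm obeys the derivative bounds needed for
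Lindeberg's method at \emph{every} matrix, so no a priori information on the non-Gaussian model is required.
In Section \ref{proof} we return from the norm to $p$ and its zeros.

Several ingredients are borrowed. The passage from log-determinants to local statistics is that of \cite{TV2}. Controlling a polynomial
through its successive derivatives in a replacement argument is an idea from the theory of pseudorandom generators \cite{Kane,KM}.
Logarithmic derivatives of determinants are also used in \cite{H2}, and zeros along a law-preserving deformation in \cite{CKMYZ}.
The second moment computations for weak spikes are in the manner of \cite{MRZ}. Lemma \ref{odd} is a form of the method of unmatched indices
\cite{SX}. The interpolation formula and the fourth cumulant corrections to traces are classical \cite{LP}.

Below, $C$ and $c$ are positive constants with the dependence stated in Theorem \ref{main}, which may vary between occurrences, and
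$n$ is large. We write $|\cdot|$ for Euclidean and Frobenius norms, $\|\cdot\|$ for the operator norm and $\|\cdot\|_q$ for the norm in $L^q$.
We take $\delta\le10^{-3}$, fix an even integer $q\ge20/\delta$, and put
$$
\Lambda=n^{\delta},\qquad\gamma=\Lambda n^{-1/2}.
$$
We always assume $1\le r\le n^{\delta^2}$.

\section{Auxiliary Results}\label{aux}
In this section and the next, $Z$ is a standard Gaussian vector in $\M$, independent of $O$. We use two classical facts about a polynomial $h$ of degree at most $j$
with values in a Banach space. In one variable, Markov's inequality gives $\sup_{[-1,1]}|h'|\le j^2\sup_{[-1,1]}|h|$. In any number of variables, for a
log-concave probability measure, $h\not\equiv0$ and $u\ge1$, Theorem 8 of Carbery and Wright \cite{CW} gives
\begin{equation}\label{CW}
\Pr\{|h|\le\varepsilon\|h\|_u\}\le Cuj\,\varepsilon^{1/j}.
\end{equation}
Note that $p\in\PP_r$ has degree at most $rj$ along a sum of $j$ simple tuples. In particular its total degree is at most $rmn$.

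\subsection{Concentration}
\begin{lem}\label{conc}
Let $K\ge1$ and let $F:\M\to\mathbb R$ be $n^K$-Lipschitz. Suppose that $|F(X+A)-F(X)|\le1$ for all $X$ and all simple $A$ with $|A|\le\sqrt n$. Then
$$
\E e^{u(F(Z)-\E F(Z))}\le\exp(CK^2u^2\log^4n),\qquad u\in\mathbb R.
$$
\end{lem}
\begin{proof}
Let $V<\infty$ be the supremum of the variance of $F(X+\sqrt tZ)$ over $X\in\M$ and $0<t\le1$. Fix $X$ and $t$, and put
$f(Z)=F(X+\sqrt tZ)$ and $h=\E f(Z)Z$. Let $\sum_ih_iu_iv_i^T$, with $h_1\ge h_2\ge\dots$, be the singular value decomposition of one
component of $h$. For $j\le n$, $0<\tau\le1/4$ and independent random signs $\varepsilon_i$, place in that component the matrix
$$
A=\frac{\tau}{\sqrt j}\Big(\sum_{i\le j}\varepsilon_iu_i\Big)\Big(\sum_{i\le j}\varepsilon_iv_i\Big)^T .
$$
This is a simple tuple with $|A|=\tau\sqrt j$. The density of $Z+A$ with respect to the law of $Z$ is
$D=\mathbf E_A\, e^{\langle A,Z\rangle-|A|^2/2}$. For an independent copy $A'$ we have
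$\langle A,A'\rangle=\tau^2j^{-1}(\sum_i\varepsilon_i\varepsilon_i')^2$. The moments of a normalized sum of signs are at most the Gaussian ones, so
$$
\|D-1-\langle\E A,Z\rangle\|_2^2=\E\big(e^{\langle A,A'\rangle}-1-\langle A,A'\rangle\big)\le C\tau^4 .
$$
Consequently
$$
1\ge\E f(Z)(D-1)\ge\langle\E A,h\rangle-C\tau^2\sqrt V\ge\tau\sqrt j\,h_j-C\tau^2\sqrt V .
$$
The choice $\tau=\frac14(1+V)^{-1/4}$ gives $h_j^2\le C(1+V)^{1/2}/j$. Therefore $|h|^2\le C(1+V)^{1/2}\log n$.

Let $P_tF(X)=\E F(X+\sqrt tZ)$. Then $h=\sqrt t\,\nabla P_tF(X)$, and also $|\nabla P_tF|\le n^K$. Hence
$$
V':=\int_0^1\sup_X|\nabla P_tF(X)|^2\,dt\le CK(1+V)^{1/2}\log^2n .
$$
If $Z_u$ is a Brownian motion in $\M$, the martingale $P_{t-u}F(X+Z_u)$, $0\le u\le t$, has quadratic variation at most $V'$.
Thus $V\le V'$, which forces $V'\le CK^2\log^4n$. The exponential of the same martingale, for $t=1$ and $X=0$, gives the claim.
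\end{proof}

\begin{lem}\label{logp}
Let $B=Cr^8\log^6n$ with $C$ large. For every nonzero $p\in\PP_r$ there is $\mu\in\mathbb R$ such that for all $u\ge0$
$$
\E|p(Z)|^u\le e^{u\mu+Bu^2},\qquad\E(\log|p(Z)|-\mu)^2\le B,\qquad\Pr\{\log|p(Z)|<\mu-B\}\le 1/n .
$$
\end{lem}
\begin{proof}
As a function of one coordinate of $Z$, the tensor $\nabla^jp$ is a polynomial $h$ of degree at most $r$, and
$\|h'\|_2\le\sqrt r\,\|h\|_2$ for the Gaussian measure. Apply (\ref{CW}) in this coordinate, and take a union bound over the coordinates and over $j\le rmn$.
With probability at least $1-n^{-20}$ we get $|\nabla^{j+1}p(Z)|\le n^{Cr}|\nabla^jp(Z)|$ for all $j$.

Let $\mathcal A_j$ be the set of sums of $j$ simple tuples of norm at most $\sqrt n$, with $\mathcal A_0=\{0\}$. On the above event, Taylor's formula gives, for $A\in\mathcal A_j$,
$$
|p(Z+A)|\le|p(Z)|\sum_{i\le rj}\frac{(n^{Cr}j\sqrt n)^i}{i!}\le n^{Kj}|p(Z)|,\qquad K=Cr^2 .
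$$
Define
$$
M(X)=\sup_{j\ge0}\ \sup_{A\in\mathcal A_j}n^{-Kj}|p(X+A)| .
$$
Then $0<M<\infty$, $M\ge|p|$, and $M(Z)=|p(Z)|$ with probability at least $1-n^{-20}$. Adding an element of $\mathcal A_1$ changes
$\log M$ by at most $K\log n$. For a coordinate vector $E$ and $|t|\le1$, Markov's inequality gives $M(X+tE)\le(1+r^2n^K|t|)M(X)$, so $\log M$ is $n^{2K}$-Lipschitz.
By Lemma \ref{conc}, $\log M(Z)$ is sub-Gaussian around $\mu=\E\log M(Z)$ with variance parameter $CK^4\log^6n$.

This proves the first and third bounds. It also proves the second, apart from the contribution of the event $M(Z)\neq|p(Z)|$.
By (\ref{CW}), $\log|p(Z)|$ is within $Cn^3$ of its median in $L^4$, and the median is within $C\sqrt B$ of $\mu$. So that contribution is at most $Cn^{6}n^{-10}$.
\end{proof}

\subsection{Randomly rotated perturbations}
\begin{lem}\label{spike}
There is an absolute constant $\tau_0\in(0,1]$ with the following property. Let all components of $A\in\M$ be supported in the same $b\times b$ principal submatrix,
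and let $\sum_\nu\|A^{(\nu)}\|^2\le\tau^2n$ with $\tau\le\tau_0$. Then the density $D$ of $Z+OAO^T$ with respect to the law of $Z$ satisfies $\E D^2\le e^{C\tau^2b^2}$.
\end{lem}
\begin{proof}
Let $O_b$ be the corresponding submatrix of $O$. Then
$$
\E D^2=\E e^{\langle A,OAO^T\rangle}\le\E e^{\tau^2n|O_b|^2}.
$$
The function $|O_b|$ is $1$-Lipschitz, it has the same law on both components of $\mathrm O(n)$, and $\E|O_b|^2=b^2/n$. Concentration on
$\mathrm{SO}(n)$ \cite[Theorem 5.17]{Me} gives $\Pr\{\sqrt n\,|O_b|>b+u\}\le e^{-cu^2}$. Hence $\E e^{\tau_0^2n|O_b|^2}\le e^{Cb^2}$ for small $\tau_0$,
and Jensen's inequality gives the bound for $\tau\le\tau_0$.
\end{proof}

\section{The Derivatives of a Polynomial at a Gaussian Point}\label{gauss}
Write $p^O(X)=p(OXO^T)$. In this section $\alpha$ runs over the multi-indices in the $mn^2$ coordinates of $\M$, and $E_a$ are the coordinate vectors.

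\begin{prop}\label{key}
For every nonzero $p\in\PP_r$,
$$
\E\log\sum_\alpha\Big(\frac8\gamma\Big)^{q|\alpha|}\Big|\frac{\partial^\alpha p^O(Z)}{p^O(Z)}\Big|^q\le Cn^{-\delta/20}.
$$
\end{prop}
\begin{proof}
The tuple $OZO^T$ is standard Gaussian and independent of $O$. So we may replace $p^O(Z)$ by $p(Z)$, and $\partial^\alpha p^O(Z)$ by the derivative
$D_\alpha$ of $p$ at $Z$ in the rotated directions $OE_aO^T$. Put $\eta=n^{-\delta/2}$ and $d=|\alpha|\ge1$. Note that $B\le n^{9\delta^2}$.

\emph{Step 1: a bound for all orders.} A change of one row or one column is simple. So $D_\alpha=0$ unless $\alpha$ involves at most $r$
entries in each row and each column of each matrix. In that case consider $A=\sum_at_aE_a$, where $a$ runs over the support of $\alpha$ and
$|t_a|\le\eta\sqrt n/(r\sqrt m)$. It satisfies the assumptions of Lemma \ref{spike} with $\tau=\eta$ and $b\le2d$.
Let $u=2+\eta b$. By interpolation, $\|D\|_{u/(u-1)}\le\|D\|_2^{2/u}$. H\"older's inequality and Lemma \ref{logp} give
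$$
\E|p(Z+OAO^T)|^q\le\exp\big(C\eta^2b^2/u+q\mu+Bq^2u\big)\le\exp\big(q\mu+2Bq^2+d\big).
$$
Now $p(Z+OAO^T)$ is an $L^q$-valued polynomial of degree at most $r$ in each $t_a$. Applying Markov's inequality $d$ times, we get
\begin{equation}\label{large}
\E|D_\alpha|^q\le\Big(\frac{Cr^3}{\eta\sqrt n}\Big)^{qd}e^{q\mu+2Bq^2}.
\end{equation}
The factor $e^{2Bq^2}$ is harmless only for $d\ge B$. The next two steps deal with $d<B$.

\emph{Step 2: a zero-free disc.} Let $A$ be supported in a $b\times b$ principal submatrix, with $b\le2B$ and $\sum_\nu\|A^{(\nu)}\|^2\le n$.
The polynomial $h(t)=p(Z+tOAO^T)$ has degree at most $rmb$. For real $t$ put $e(t)=\E\log|h(t)|-\E\log|h(0)|$.
If $b|t|\le\tau_0$, Lemmas \ref{logp} and \ref{spike} give $|e(t)|\le\sqrt B\,\|D-1\|_2\le C\sqrt B\,b|t|$.
If $b|t|>\tau_0$, factor $h$ into linear factors. This shows that $\log|h(t)|$ exceeds the mean of $\log|h|$ over $[-\tau_0/b,\tau_0/b]$ by at most
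$rmb\,(C+\log(b|t|/\tau_0))$. In both cases
$$
e(t)\le C\sqrt B\,b^{3/2}|t|^{1/2}.
$$
We integrate this inequality against the Cauchy density of scale $\eta$. For every $a\in\mathbb C$,
$$
\int_{\mathbb R}\log|t-a|\,\frac{\eta\,dt}{\pi(t^2+\eta^2)}=\frac12\log\big((\mathrm{Re}\,a)^2+(|\mathrm{Im}\,a|+\eta)^2\big)\ge\frac12\log(|a|^2+\eta^2).
$$
Summing over the zeros $a$ of $h$, we obtain
$$
\E\sum_a\log\Big(1+\frac{\eta^2}{|a|^2}\Big)\le CB^2\sqrt\eta .
$$
So, outside an event of probability $CB^2\sqrt\eta$, the polynomial $h$ has no zero of modulus at most $\eta$. In that case
\begin{equation}\label{line}
|h^{(d)}(0)|\le(rmb/\eta)^d\,|p(Z)| .
\end{equation}

\emph{Step 3: low orders.} Fix $d<B$ and put $b=2d$. Let $\Gamma$ be a standard Gaussian $n\times b$ matrix, and let $Y$ be an $m$-tuple of $b\times b$ matrices
with independent entries uniform on $[-1,1]$. For fixed $Z$,
$$
H(\Gamma,Y)=\partial_t^{\,d}\,p(Z+t\,\Gamma Y\Gamma^T)\big|_{t=0}
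$$
is a polynomial of degree at most $3d$ in $(\Gamma,Y)$, homogeneous of degree $d$ in $Y$. In the polar decomposition $\Gamma=U\Sigma$ the factors are independent,
and we may take $U$ to be the first $b$ columns of $O$. Let $\mathcal E$ be the event that the spectrum of $\Sigma$ lies in $[\sqrt n/2,2\sqrt n]$. Its probability is at least $0.9$.

On $\mathcal E$, Step 2 applies to $A=\Sigma Y\Sigma/(4b\sqrt{mn})$. By (\ref{line}), for all $Z$ outside a set of probability $CB^2\sqrt\eta$, the bound
$$
|H|\le(Crb^2\sqrt n/\eta)^d\,|p(Z)|
$$
holds with conditional probability at least $1/2$. For such $Z$, inequality (\ref{CW}) shows that the conditional $L^q$ norm of $H$ is at most $(Cd)^{3d}$ times the right side.

Let $|\alpha|=d$. A permutation of the indices can be absorbed in $O$, so in estimating $\mathbf E_O|D_\alpha|^q$ we may assume that $\alpha$ is supported in the upper left $b\times b$ corners.
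Then $OE_aO^T=\Gamma Y_a\Gamma^T$, where on $\mathcal E$ the entries of $Y_a=\Sigma^{-1}E_a\Sigma^{-1}$ are at most $4/n$ in modulus. By polarization, on $\mathcal E$,
$$
|D_\alpha|\le(4e/n)^d\sup_Y|H(\Gamma,Y)|\le(Cb^2/n)^d\big(\mathbf E_Y|H(\Gamma,Y)|^q\big)^{1/q}.
$$
For the last inequality, expand $H(\Gamma,\cdot)$ in orthonormal products of Legendre polynomials. At most $(mb^2+1)^d$ of them occur, and each is bounded by $3^{d/2}$.
Given $Z$, the variable $D_\alpha$ is independent of $\mathcal E$. Therefore
\begin{equation}\label{small}
\mathbf E_O|D_\alpha|^q\le\Big(\frac{Crd^7}{\eta\sqrt n}\Big)^{qd}|p(Z)|^q .
\end{equation}
This holds for all $\alpha$ with $1\le|\alpha|<B$ at once, for $Z$ outside a set of probability $CB^3\sqrt\eta\le Cn^{-\delta/5}$.

\emph{Step 4: summation.} The fractions in (\ref{large}) and (\ref{small}) are at most $\gamma n^{-\delta/4}/8$. There are at most $(mn^2)^d$ multi-indices of order $d$, and
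$(mn^2)^dn^{-qd\delta/4}\le n^{-2d}$. Put $\Theta=\sum_\alpha(8/\gamma)^{q|\alpha|}|D_\alpha|^q$.

When (\ref{small}) holds, the terms of $\Theta$ with $1\le|\alpha|<B$ have total conditional expectation at most $2n^{-2}|p(Z)|^q$. By (\ref{large}), the terms with $|\alpha|\ge B$
have total expectation at most $2n^{-2B}e^{q\mu+2Bq^2}$, while $|p(Z)|^q\ge e^{q\mu-qB}$ with probability at least $1-1/n$.
So the nonnegative variable $\log(\Theta/|p(Z)|^q)$ exceeds $2/n$ with probability at most $Cn^{-\delta/5}$. Its $L^2$ norm is at most $CB$, by Lemma \ref{logp} and the bound
$\E\Theta\le2e^{q\mu+2Bq^2}$. Hence its mean is at most $2/n+CBn^{-\delta/10}$.
\end{proof}

\section{Comparison of Regularized Determinants}\label{comp}
From now on $x_a$ denotes the independent variables of unit variance from which $X$ is built. They are coordinates on $\M_0$, and multi-indices refer to them.
For $\zeta\in\mathbb R^m$ let $X_\zeta=(e^{\zeta_\nu/n}X^{(\nu)})_\nu$, so that $p(\widehat X)=p^O(X_\zeta)$.

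Let $2r\le n^{\delta^2}$, and let $p\in\PP_r$ be not identically zero on $\M_0$. Define the following functions of $(X,O)$:
$$
p_\alpha=\gamma^{-|\alpha|}\partial^\alpha p^O(X),\qquad\N=\sum_\alpha|p_\alpha|^q,\qquad\N^*=\sum_\alpha2^{|\alpha|}|p_\alpha|^q,\qquad N(p)=\N^{1/q}.
$$
The norm $N(p)$ is positive everywhere, and $N(p)\ge|p^O|$. A Gaussian matrix of type $\pm1$ can be written as $(Z^{(\nu)}\pm Z^{(\nu)T})/\sqrt2$, and this substitution
maps $\PP_r$ into $\PP_{2r}$. So Proposition \ref{key} gives, for each fixed $\zeta$ with $|\zeta|^2\le\delta\log n$,
\begin{equation}\label{gaussN}
\E\log\frac{\N^*(G_\zeta,O)}{|p^O(G_\zeta)|^q}\le Cn^{-\delta/20}.
\end{equation}

By an \emph{observable} we mean the real or imaginary part of $p^O/N(p)$, or a convergent integral $\int\log N(p)\,\varpi(dp)$. Here $\varpi$ is a signed measure of total variation at most $1$
on the set of such polynomials.

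\begin{prop}\label{compare}
Let $\Phi=F(Y_1,\dots,Y_k)$, where the $Y_i$ are observables and $F$ is $1$-Lipschitz with $|F|\le1$. Then
$$
|\E\Phi(X_\zeta,O)-\E L_n\Phi(G,O)|\le Cn^{-c}.
$$
\end{prop}

The rest of the section proves this. By mollifying $F$ at a scale which is a small negative power of $n$, we may assume that its derivatives up to order $20$ are bounded by $1$.
We may also discard the event $|\zeta|^2>\delta\log n$, of probability $O(n^{-c})$. Until the last paragraph of the section $\zeta$ is fixed, and $\N$, $\N^*$ and $\Phi$ are evaluated
at $(X_\zeta,O)$ but regarded as functions of $(X,O)$. This changes the bounds on their derivatives only by constants.

\subsection{Flat functions}
A function $\psi$ on $\M_0$ is \emph{$K$-flat} if $|\partial^\beta\psi|\le K\gamma^{|\beta|}$ everywhere, for $0\le|\beta|\le20$.

We have $\partial^\beta p_\alpha=\gamma^{|\beta|}p_{\alpha+\beta}$. Let $\mathcal A$ be a set of multi-indices such that $\alpha\in\mathcal A$ implies $\alpha+\beta\in\mathcal A$ for all $\beta$.
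Since $q$ is even, Leibniz's rule and H\"older's inequality give
\begin{equation}\label{self}
\Big|\partial^\beta\sum_{\alpha\in\mathcal A}|p_\alpha|^q\Big|\le C\gamma^{|\beta|}\sum_{\alpha\in\mathcal A}|p_\alpha|^q,\qquad|\beta|\le20 .
\end{equation}
The same bound holds for $\N^*$. Hence the derivatives of order $j=1,\dots,20$ of any observable, and of $\log\N^*$, are $O(\gamma^j)$ everywhere. In particular $\Phi$ is $C$-flat.

Let $X(\theta)=\sqrt\theta\,X+\sqrt{1-\theta}\,G$ for $0\le\theta\le1$, with $X$ and $G$ independent. For a variable $x$ of $X(\theta)$ and a standard normal variable $x'$, Taylor's formula gives
\begin{equation}\label{lind}
\E h(x)-\E h(x')=\int h'''\,d\vartheta,
\end{equation}
where $\vartheta$ is a signed measure of total variation at most $C$.

Let $\Omega$ be a $K$-flat function which is invariant under orthogonal conjugation. Put
$$
\Psi(X,O)=\Omega(X)\Phi(X,O),\qquad\psi(X)=\mathbf E_O\Psi(X,O).
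$$
The function $\psi$ is $CK$-flat. It is invariant under conjugation by diagonal sign matrices, because such a matrix can be absorbed in $O$ at the cost of changing the signs of some
$p_\alpha$ with $\alpha\ne0$. In the next three lemmas, expectations are taken at $X(\theta)$ unless indicated otherwise.

\begin{lem}\label{odd}
Let $|\beta|\le6$ and $l\le3$. Suppose that $l$ of the indices $1,\dots,n$ occur an odd number of times as row or column indices in $\partial^\beta$. Then
$$
|\E\partial^\beta\psi|\le CK\gamma^{|\beta|}(\Lambda^3n^{-1/2})^l .
$$
\end{lem}
\begin{proof}
Call these indices $i_1,\dots,i_l$. The function $\partial^\beta\psi$ is odd under the sign change of each of them. Let $\mathcal B_0$ be the set of variables with both indices among $i_1,\dots,i_l$.
For $j\ge1$ let $\mathcal B_j$ be the set of the remaining variables with one index equal to $i_j$. By (\ref{lind}), making the variables in $\mathcal B_0$ Gaussian costs
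$CK\gamma^{|\beta|+3}$, and $\gamma^3\le(n\gamma^3)^l$. Next, write the law of each $\mathcal B_j$, $j\ge1$, as the Gaussian law plus a difference, and expand the product.
A term in which some $\mathcal B_j$ is Gaussian vanishes by oddness. In the one remaining term, telescope each difference over its $O(n)$ variables and use (\ref{lind}).
This gives $CK\gamma^{|\beta|}(n\gamma^3)^l$.
\end{proof}

\subsection{Fourth derivatives}
Fix $\nu$. For $i\ne j$ let $\partial_{ij}$ be the derivative in the direction $E_{ij}=e_ie_j^T+\epsilon_\nu e_je_i^T$ of the $\nu$-th matrix. Write $\mathrm{Av}$ for the average over distinct indices $i,j,i',j'$.
The function $\psi$ is not orthogonally invariant. The next lemma shows that its fourth derivatives nevertheless behave as if it were.

\begin{lem}\label{iso}
We have
$$
\mathrm{Av}\,\E\partial_{ij}^4\psi=3\,\mathrm{Av}\,\E\partial_{ij}^2\partial_{i'j'}^2\psi+6\,\mathrm{Av}\,\E\partial_{ij}\partial_{i'j}\partial_{i'j'}\partial_{ij'}\psi+O(K\gamma^4\Lambda^3n^{-1/16}).
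$$
\end{lem}
\begin{proof}
Let $I\ni i$ and $J\ni j$ be disjoint sets of $b=\lfloor n^{1/16}\rfloor$ indices each. Call a variable \emph{marked} if one of its indices lies in $I\cup J$.
Let $\widetilde X$ be $X(\theta)$ with all marked variables replaced by independent standard normal ones. By (\ref{lind}), this replacement changes the expectation of a fourth derivative of $\psi$
by $O(K\gamma^4\,bn\gamma^3)$.

Let $\upsilon\in[0,1]$ be the fraction of the sum $\N$ contributed by the $\alpha$ which involve a marked variable. We first show that $\upsilon$ is small on average.
A given $\alpha$ involves a marked variable for at most a fraction $4b|\alpha|/n$ of the choices of $I$ and $J$. By Jensen's inequality, the average of $\upsilon$ over these choices is at most
$(4b/n)\log_2(\N^*/\N)$. By (\ref{gaussN}) and (\ref{lind}), the expectation of $\log(\N^*/\N)$ at $X(\theta)$ is at most $Cn^2\gamma^3$. Moreover $\upsilon$ is $C$-flat by (\ref{self}).
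Therefore, on average over $I$ and $J$,
\begin{equation}\label{touch}
\E\upsilon(\widetilde X,O)\le Cbn\gamma^3 .
\end{equation}

Let $u$ and $v$ be vectors supported on $I$ and $J$, with entries $\pm b^{-1/2}$ there. Choose an orthogonal matrix $V$ which acts only on the coordinates in $I\cup J$ and satisfies $Ve_i=u$, $Ve_j=v$.
Put $E=VE_{ij}V^T=\sum_{i'\in I,\,j'\in J}u_{i'}v_{j'}E_{i'j'}$. We compare functions along the two lines
$$
t\mapsto(X+tE,\ O)\qquad\text{and}\qquad t\mapsto(V^TXV+tE_{ij},\ OV),
$$
and use a prime for the second. Along these lines $p^O$ and $\Omega$ take the same values. So does every $p_\alpha$ which involves no marked variable. Thus
\begin{equation}\label{same}
(1-\upsilon)\N=(1-\upsilon')\N' .
\end{equation}
By (\ref{self}), $|\partial_t^l\upsilon|\le C(b\gamma)^l\upsilon$ for $l\le4$, and likewise for $\upsilon'$.

We also have the crude bound $|\log(\N'/\N)|\le Crb\log n\le Cb^2$. Indeed, $p^O$ has degree at most $4mbr$ in the marked variables. So, once the unmarked part of $\alpha$ is fixed,
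there are at most $n^{Crb}$ nonzero $p_\alpha$. Each $p'_\alpha$ is a combination of these with coefficients at most $n^{Crb}$, and conversely.

Let $f$ be either $\log N(p)$ or $p^O/N(p)$. Then at $t=0$
$$
|\partial_t^l(f-f')|\le Cb^2(b\gamma)^l(\upsilon+\upsilon'),\qquad0\le l\le4 .
$$
If $\upsilon,\upsilon'\le1/2$, this follows from (\ref{same}). Otherwise it follows from the bounds for $f$ and $f'$ separately, together with the crude bound.
By the chain rule,
$$
|\partial_t^4(\Psi-\Psi')|\le CKb^6\gamma^4\int(\upsilon+\upsilon')\,d\overline\varpi,
$$
where $\overline\varpi$ is a positive measure of mass at most $k$ on the polynomials occurring in the observables.
The pairs $(\widetilde X,O)$ and $(V^T\widetilde XV,OV)$ have the same law. So (\ref{touch}) gives, on average over $I,J,i,j$,
$$
\E\partial_{ij}^4\psi(\widetilde X)=\E\partial_E^4\psi(\widetilde X)+O(K\gamma^4\,b^7n\gamma^3).
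$$

Finally we average over the signs in $u$ and $v$. In the expansion of $\partial_E^4$, the four row indices must then be paired, and so must the four column indices.
Of the nine pairs of pairings, three produce $\partial_{ij}^2\partial_{i'j'}^2$ and six produce $\partial_{ij}\partial_{i'j}\partial_{i'j'}\partial_{ij'}$. The terms with further coincidences contribute $O(K\gamma^4/b)$.
It remains to return from $\widetilde X$ to $X(\theta)$, and to note that $b^7n\gamma^3+1/b\le C\Lambda^3n^{-1/16}$.
\end{proof}

\subsection{The evolution equation}
Let $g_\theta$ be the density of $\bigotimes_\nu N(0,w_\nu(2+\kappa_\nu\theta^2))\otimes N(\kappa_\nu\theta^2,4w_\nu)$, and put $\theta_1=1-\Lambda^{-5}$.
Since $\kappa_\nu\ge-2$, we have $2+\kappa_\nu\theta^2\ge\Lambda^{-5}$ for $\theta\le\theta_1$.

\begin{lem}\label{evol}
For $0<\theta<1$ we have $\big|\frac d{d\theta}\E\psi\big|\le CK\Lambda^4$. For $0<\theta\le\theta_1$,
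$$
\frac d{d\theta}\E\psi=\E\big[\psi\cdot(\partial_\theta\log g_\theta)(y)\big]+O(K\Lambda^{21}n^{-1/16}).
$$
\end{lem}
\begin{proof}
Gaussian integration by parts and the cumulant expansion give
$$
\frac d{d\theta}\E\psi=\sum_\nu\sum_{a}\Big(\frac{\sqrt\theta\,\E\xi_\nu^3}4\,\E\partial_a^3\psi+\frac{\kappa_\nu\theta}{12}\,\E\partial_a^4\psi\Big)+O(Kn^2\gamma^5),
$$
where $a$ runs over the variables of the $\nu$-th matrix. The diagonal variables contribute $O(Kn\gamma^3)$. By Lemma \ref{odd} with $l=2$, the other third derivatives contribute $O(K\Lambda^9n^{-1/2})$. Hence
\begin{equation}\label{fourth}
\frac d{d\theta}\E\psi=\sum_\nu\frac{\kappa_\nu\theta}{12w_\nu}\,n^2\,\mathrm{Av}\,\E\partial_{ij}^4\psi+O(K\Lambda^9n^{-1/2}).
\end{equation}
This proves the first claim.

For the second, fix $\nu$, put $\varkappa=\kappa_\nu\theta^2$, and let $x_{ij}$ be the entries of $X^{(\nu)}(\theta)$. With sums over distinct indices, define
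\begin{equation}\label{PQ}
P_\nu=\frac1{n^2}\sum(x_{ij}^2-1)(x_{i'j'}^2-1),\qquad Q_\nu=\frac1{n^2}\sum x_{ij}x_{i'j}x_{i'j'}x_{ij'} .
\end{equation}
For an off-diagonal entry $x$, Taylor's formula gives
\begin{align*}
\E xh(x)&=\E h'(x)+\int h''d\vartheta_1,\\
\E(x^2-1)h(x)&=c_1\E h'(x)+\tfrac12(2+\varkappa)\E h''(x)+c_3\E h'''(x)+\int h^{(4)}d\vartheta_2 ,
\end{align*}
with bounded coefficients $c_1,c_3$ and signed measures of bounded total variation. We apply these identities in each variable of a summand of $Q_\nu$ or $P_\nu$.
Terms with five or more derivatives are $O(K\gamma^5)$. For $P_\nu$ there remain the terms $\partial_{ij}^e\partial_{i'j'}^{e'}\psi$ with $e+e'\le4$.
We bound the term $e=e'=1$ by Lemma \ref{odd} with $l=3$, and the others with an odd exponent by Lemma \ref{odd} with $l=2$. The result is
\begin{align*}
\E Q_\nu\psi&=n^2\,\mathrm{Av}\,\E\partial_{ij}\partial_{i'j}\partial_{i'j'}\partial_{ij'}\psi+O(K\Lambda^5n^{-1/2}),\\
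\E P_\nu\psi&=\tfrac14(2+\varkappa)^2\,n^2\,\mathrm{Av}\,\E\partial_{ij}^2\partial_{i'j'}^2\psi+O(K\Lambda^{11}n^{-1/2}).
\end{align*}
By Lemma \ref{traces} we may replace $P_\nu$ by $R_\nu^2-w_\nu(2+\varkappa)$ and $Q_\nu$ by $T_\nu-\varkappa$. Lemma \ref{iso} now shows that, within the stated error, the $\nu$-th term of (\ref{fourth}) equals
$$
2\kappa_\nu\theta\;\E\psi\cdot\Big(\frac{R_\nu^2-w_\nu(2+\varkappa)}{2w_\nu(2+\varkappa)^2}+\frac{T_\nu-\varkappa}{4w_\nu}\Big).
$$
The bracket is the derivative in $\varkappa$ of the logarithm of the density of $N(0,w_\nu(2+\varkappa))\otimes N(\varkappa,4w_\nu)$, and $2\kappa_\nu\theta=d\varkappa/d\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compare}]
For $0\le\theta\le\theta_1$ put
\begin{equation}\label{omega}
\omega(X)=\chi\Big(\frac1{n^2}\sum_\nu\Tr\big(X^{(\nu)}X^{(\nu)T}/n\big)^q\Big),\qquad\Omega_\theta=\omega\,\chi_n(y)\,\frac{g_{\theta_1}(y)}{g_\theta(y)} .
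\end{equation}
Below, $C_m$ denotes exponents which depend only on $m$. By Lemma \ref{cut}, $\Omega_\theta$ is $C\Lambda^{C_m}$-flat.
We choose $\delta$ so small that $\Lambda^{C_m}n^{-1/16}\le n^{-1/20}$ for the finitely many $C_m$ which occur.

Since $\partial_\theta\Omega_\theta=-\Omega_\theta\,\partial_\theta\log g_\theta$, Lemma \ref{evol} shows that $\E(\Omega_\theta\Phi)(X(\theta),O)$ has derivative $O(n^{-1/20})$ in $\theta$.
Also $\omega(G)=1$ outside an event of exponentially small probability. Therefore
\begin{equation}\label{integrated}
\E\big(\omega\,\chi_n(y)\,\Phi\big)(X(\theta_1),O)=\E\frac{\chi_ng_{\theta_1}}{g_0}(y(G))\,\Phi(G,O)+O(n^{-1/20}).
\end{equation}
For $\Phi\equiv1$, Lemma \ref{clt} shows that the right side is $\int\chi_ng_{\theta_1}+O(n^{-1/20})=1-O(n^{-c})$. Since $0\le\omega\chi_n\le1$, the factor $\omega\chi_n$ can thus be removed from the left side of (\ref{integrated})
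at cost $O(n^{-c})$. By the first claim of Lemma \ref{evol} with $\Omega\equiv1$, we may then replace $\theta_1$ by $1$ on the left side at cost $O(\Lambda^{-1})$. Writing the dilation explicitly again, we have shown that
\begin{equation}\label{fixedzeta}
\E\Phi(X_\zeta,O)=\E\frac{\chi_ng_{\theta_1}}{g_0}(y(G))\,\Phi(G_\zeta,O)+O(n^{-c})
\end{equation}
for every fixed $\zeta$ with $|\zeta|^2\le\delta\log n$.

It remains to average over $\zeta$. Let $\bar\zeta\in\mathbb R^{2m}$ have $R$-coordinates $2\zeta_\nu$ and $T$-coordinates $0$. Expanding the exponentials shows that
$y(X_{\pm\zeta})=y(X)\pm\bar\zeta+O(n^{-1}\log^2n)$ when $|y(X)|^2\le C\log n$. The $\nu$-th matrix has $d_\nu=(n^2+\epsilon_\nu n)/w_\nu$ variables, and their squares sum to $d_\nu+nR_\nu/w_\nu$.
So in the same region the density of $G_\zeta$ with respect to the law of $G$ is
$$
\prod_\nu\exp\Big(-\frac{d_\nu\zeta_\nu}n+\frac{1-e^{-2\zeta_\nu/n}}2\Big(d_\nu+\frac{nR_\nu}{w_\nu}\Big)\Big)=\frac{g_0(y-\bar\zeta)}{g_0(y)}\big(1+O(n^{-1}\log^2n)\big).
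$$
Hence the right side of (\ref{fixedzeta}) equals
$$
\E\frac{(\chi_ng_{\theta_1})(y(G)-\bar\zeta)}{g_0(y(G))}\,\Phi(G,O)+O(n^{-c}).
$$
Let $\tilde g(y)$ be the integral of the numerator with respect to the law of $\zeta$ over the set $|\zeta|^2\le\delta\log n$. By the definition of $\sigma_\nu^2$ we have $\int|\tilde g-\chi_ng|\,dy\le Cn^{-c}$.
The function $|\tilde g-\chi_ng|/g_0$ is $C\Lambda^{C_m}$-Lipschitz. By Lemma \ref{clt}, its expectation at $y(G)$ is $O(n^{-c})$. This completes the proof.
\end{proof}

\section{Proof of the Main Theorems}\label{proof}
We have $\int(g/g_0)^{1+c}g_0<\infty$ for small $c$. So Lemma \ref{clt} gives $\E L_n^{1+c}\le C$, as well as $\E L_n=1+O(n^{-c})$. By H\"older's inequality,
\begin{equation}\label{UI}
\E L_nU\le C(\E U)^c\qquad\text{for every random variable }0\le U\le1 .
\end{equation}
The weight $L_n$ is invariant under conjugation. So on the Gaussian side the rotation $O$ can be dropped from every statistic of $OGO^T$.

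\begin{proof}[Proof of Theorem \ref{det}]
The quantity $U=1-|p^O|/N(p)\in[0,1]$ is a Lipschitz function of two observables. By (\ref{gaussN}) its mean at $G$ is $O(n^{-c})$. Proposition \ref{compare} and (\ref{UI}) give
\begin{equation}\label{good}
\E\Big(1-\frac{|p(\widehat X)|}{N(p)(X_\zeta,O)}\Big)\le Cn^{-c}.
\end{equation}
This bounds the probability that $p(\widehat X)=0$. Identify $\log p$ with $(\log|p|,p/|p|)$, and extend $F$ to a bounded Lipschitz function on $(\mathbb R\times\mathbb C)^k$.
If $U\le1/2$, the pair $(\log|p^O|,p^O/|p^O|)$ is within $3U$ of $(\log N(p),p^O/N(p))$. So in both expectations of the theorem we may replace the first pair by the second at cost $O(n^{-c})$.
Proposition \ref{compare} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $c_1\le\delta/20$ be an exponent which is admissible in Proposition \ref{compare} and in (\ref{good}). Take $c\le\min(c_1,\delta^2)/4$ sufficiently small. Fix $i$ and put $p_z=\det(W_i-z_i-\rho_iz)$.
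By (\ref{detclass}), the results of Section \ref{comp} apply to $p_z$ for all but finitely many $z$. The functions
$$
u(z)=\log|p_z^O|,\qquad v(z)=\log N(p_z)
$$
are subharmonic, and $D=v-u\ge0$. The statistic $S_i$ of the rotated tuple is $\frac1{2\pi}\int u\,\Delta f_i$. Its regularization $Y_i=\frac1{2\pi}\int v\,\Delta f_i$ is an observable, and
$|S_i-Y_i|\le\int_{|z|<1}D$. In view of Proposition \ref{compare}, it suffices to show that $\min(1,\int_{|z|<1}D)$ has mean $O(n^{-c}+\pi_n^c)$ on both sides.
On the Gaussian side this follows from (\ref{gaussN}) and (\ref{UI}).

At $X_\zeta$, inequality (\ref{good}) gives only
$$
\E\varepsilon\le Cn^{-c_1},\qquad\text{where }\ \varepsilon=\int_{|z|<1}\min(D,1).
$$
We must exclude large values of $D$ on a small set. Let $0\le f_0\le1$ be smooth, equal to $1$ for $|z|\le3/2$ and supported in $|z|<2$. Put $Y_0=\frac1{2\pi}\int v\,\Delta f_0$.
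This bounds the mass of the measure $\frac1{2\pi}\Delta v$ in the disc $|z|<3/2$. Let $\mathcal G\ge0$ be the Green potential of that measure in that disc. Its $L^2$ norm is at most $CY_0$.

The function $D+\mathcal G$ is nonnegative and superharmonic in $|z|<3/2$. By the weak Harnack inequality, its $L^2$ norm on the unit disc is at most $C$ times its infimum there.
If $\varepsilon\le1$, the set where $D<1$ occupies area at least $\pi-1$ of the unit disc, so this infimum is at most $1+CY_0$. The set where $D\ge1$ occupies area at most $\varepsilon$.
By the Cauchy--Schwarz inequality,
\begin{equation}\label{harnack}
\int_{|z|<1}D\le C(1+Y_0)\sqrt\varepsilon\qquad\text{if }\varepsilon\le1 .
\end{equation}

Finally, $Y_0$ exceeds the number of eigenvalues in the doubled disc by at most $C\int_{|z|<2}D$. By (\ref{gaussN}), at $G$ we therefore have $\Pr\{Y_0>n^c+1\}\le\pi_n+Cn^{-\delta/20}$.
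Since $Y_0$ is a constant multiple of an observable, Proposition \ref{compare} and (\ref{UI}) show that at $X_\zeta$
$$
\Pr\{Y_0>n^c+2\}\le C(n^{-c}+\pi_n^c).
$$
On the complement of this event, the right side of (\ref{harnack}) has mean at most $Cn^{c-c_1/2}\le Cn^{-c}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{limit}]
Every subsequence has a further subsequence along which $(\Xi_n(G),y(G))$ converges in distribution to a pair $(\Xi,y)$. By Lemma \ref{clt}, $y$ has density $g_0$. Let $f\ge0$ be smooth with compact support.
Apply Theorem \ref{main} with $\rho_n$ multiplied by a suitable constant. The Gaussian counts are tight, so $\pi_n\to0$. The weights $L_n$ are uniformly integrable. Hence, along the subsequence,
$$
\E\exp\Big(-\int f\,d\Xi_n(\widehat X)\Big)\longrightarrow\E\frac{g(y)}{g_0(y)}\exp\Big(-\int f\,d\Xi\Big).
$$
So $\Xi_n(\widehat X)$ converges along it to the law with density $\E[g(y)/g_0(y)\mid\Xi]$ with respect to the law of $\Xi$. This density is positive, and in case (a) it equals $1$.
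\end{proof}

\section{Appendix}
\begin{lem}\label{traces}
Let $P_\nu$ and $Q_\nu$ be as in {\rm(\ref{PQ})}, and let $\varkappa=\kappa_\nu\theta^2$. At $X(\theta)$, uniformly in $0\le\theta\le1$,
$$
\E|R_\nu^2-w_\nu(2+\varkappa)-P_\nu|+\E|T_\nu-\varkappa-Q_\nu|\le Cn^{-1/2}.
$$
\end{lem}
\begin{proof}
We drop the index $\nu$. All error terms in this proof are in $L^2$. We have $R=R'+O(n^{-1/2})$, where $R'=n^{-1}\sum_{i\ne j}(x_{ij}^2-1)$.
Expand $R'^2$. The pairs of entries with four distinct indices give $P$. The pairs which belong to the same variable give $w(2+\varkappa)+O(1/n)$.
There remain $O(n^3)$ centered terms, each orthogonal to all but a bounded number of the others. They give $O(n^{-1/2})$.

Next, $\Tr(XX^T)^2$ is the sum of $x_{ij}x_{i'j}x_{i'j'}x_{ij'}$ over all indices. Let $\Delta_i=\sum_jx_{ij}^2-n-\epsilon$, so that $\sum_i\Delta_i=nR$. The terms with $i=i'$ give
$$
\sum_i(n+\epsilon+\Delta_i)^2=n^3+2\epsilon n^2+2n^2R+(2+\varkappa)n^2+O(n^{3/2}),
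$$
because the $\Delta_i^2$ have mean $(2+\varkappa)n+O(1)$, variance $O(n^2)$ and bounded covariances. The terms with $j=j'$ give the same expression. The terms with both coincidences give $(3+\varkappa)n^2+O(n)$.
The terms with distinct indices give $n^2Q$. Each of the remaining $O(n^3)$ terms contains a diagonal entry to the first power and is orthogonal to all but a bounded number of the others.
Altogether,
$$
n^{-2}\Tr(XX^T)^2=2n+4\epsilon+4R+1+\varkappa+Q+O(n^{-1/2}).\qedhere
$$
\end{proof}

\begin{lem}\label{clt}
For every $1$-Lipschitz function $h$ on $\mathbb R^{2m}$ we have $|\E h(y(G))-\int hg_0|\le Cn^{-1/4}$.
\end{lem}
\begin{proof}
By the preceding proof we may replace $y(G)$ by $(R'_\nu,Q_\nu)_\nu$. These variables belong to the second and fourth Wiener chaos. They are uncorrelated, with variances $2w_\nu+O(1/n)$ and $4w_\nu+O(1/n)$.
The fourth cumulant of $R_\nu'$ is $O(n^{-2})$. That of $Q_\nu$ is $n^{-8}$ times a sum over connected pairings of the edges of four $4$-cycles. The resulting graph is connected, has at most eight edges and
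minimal degree at least two, and contains a $4$-cycle. So it has at most seven vertices, and the cumulant is $O(1/n)$.

By the multivariate fourth moment theorem \cite[Theorem 6.2.2]{NP}, the Wasserstein distance between such a vector and the normal vector with the same covariance is at most $C$ times the fourth root of the largest
fourth cumulant.
\end{proof}

\begin{lem}\label{cut}
The functions $\Omega_\theta$ in {\rm(\ref{omega})} are $C\Lambda^{C_m}$-flat, uniformly in $0\le\theta\le\theta_1$, where $C_m$ depends only on $m$.
\end{lem}
\begin{proof}
By H\"older's inequality for Schatten norms, on the support of $\omega$ the derivatives of order $j\le20$ of the argument of $\chi$ in (\ref{omega}) are $O(n^{-j/2})$.
On this support we also have $\|X^{(\nu)}\|\le2\Lambda\sqrt n$. Hence the derivatives of $R_\nu$ and $T_\nu$ of order $j\ge1$ are $O(\Lambda^3n^{-j/2})$ there.

On the support of $\chi_n$ we have $|y|^2\le2\log\Lambda$, and
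$$
g_{\theta_1}(y)/g_\theta(y)\le C\Lambda^{5m/2}\exp\big(|y|^2/4+C|y|\big).
$$
Each differentiation of this ratio in $y$ costs at most a factor $C\Lambda^5(1+|y|)$. The chain rule gives the claim.
\end{proof}

\end{document}
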